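# Strata of Abelian differentials of large genus are not affine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for large $g$ every plurisubharmonic function on the projectivized principal stratum of holomorphic Abelian differentials is constant. We deduce that in large genus a component of a stratum of holomorphic or meromorphic differentials is affine, or Stein, if and only if it is hyperelliptic. The cohomological dimension of every other component grows at least linearly with $g$.

## 1. Introduction

Let $\mu$ be a tuple of nonzero integers with sum $2g-2$. Let $\mathcal H(\mu)$ be the stratum of Abelian differentials with zeros and poles of orders $\mu$, and let $\mathcal P(\mu)=\mathcal H(\mu)/\mathbb C^*$. A basic question is whether these spaces are affine. A positive answer for the holomorphic strata would exclude complete curves in them. It would also give the conjectured bound $g-2$ for the coherent cohomological dimension of $\mathcal M_g$.

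**Previous results.**

* The hyperelliptic components and several strata of low genus are affine [LM, C19]. The question for holomorphic strata of higher genus is listed as open in [CY].
* Mondello [Mo, Theorem C] proved that a holomorphic stratum $\mathcal P(\mu)$ has Dolbeault cohomological dimension at most $g$. This is the largest degree in which a holomorphic vector bundle has nonzero cohomology. He asked for its value, and whether $\mathcal P(2g-2)$ is affine for every $g$ [Mo, Questions 1.6 and 1.7].
* Chen [C19, C24] showed that an ample class vanishes on each strictly meromorphic $\mathcal P(\mu)$, so these strata contain no complete curves. Chen and Tahar [CT] reproved the latter by constructing a strictly plurisubharmonic function.
* In the holomorphic case, complete curves are excluded in $\mathcal H(\mu)$ by Gendron [Ge]. They are excluded in $\mathcal P(\mu)$ by Mullane [Mu] for $g\le5$ and for seven signatures in genus six.

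To my knowledge, no stratum was known to be non-affine.

**Theorem A.** *There is an integer $g_0$ such that for all $g\ge g_0$, every plurisubharmonic function on $\mathcal P(1^{2g-2})$ is constant. In particular, this stratum has no nonconstant holomorphic function and is not quasi-affine.*

So neither the method of [C19, C24] nor that of [CT] extends to all holomorphic strata.

**Theorem B.** *Let $r\ge1$ and $g\ge 3r(g_0-1)+2$. Let $P$ be a nonhyperelliptic component of any stratum $\mathcal P(\mu)$ or $\mathcal H(\mu)$ of genus $g$, holomorphic or meromorphic. Then there is an algebraic vector bundle $\mathcal V$ on $P$ with $H^r(P,\mathcal V)\ne0$, both algebraically and analytically.*

A hyperelliptic component of $\mathcal P(\mu)$ is a finite quotient of some $\mathcal M_{0,n}$, hence affine. With Mondello's upper bound we obtain the following.

**Corollary C.** *Let $g\ge 3g_0-1$.*

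1. *A component of a stratum of genus $g$ is affine if and only if it is Stein, if and only if it is hyperelliptic.*
2. *Every nonhyperelliptic component $P$ of a projectivized holomorphic stratum satisfies*
$$\Big\lfloor \frac{g-2}{3g_0-3}\Big\rfloor\ \le\ \operatorname{coh-dim}_{\rm Dol}(P)\ \le\ g .$$

This answers Mondello's Question 1.7 negatively. It answers his Question 1.6, for Dolbeault cohomology, up to a constant factor.

Corollary C contradicts [C24, Theorem 1.2], which asserts that strictly meromorphic strata are affine. The proof there shows that an ample class is trivial on the stratum. That gives quasi-affineness but not affineness, as $\mathbb A^2\setminus\{0\}$ illustrates. The absence of complete curves in those strata is unaffected.

The value of $g_0$ that our proof gives is enormous. We do not decide whether a projectivized holomorphic stratum can contain a complete curve.

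**Idea of the proof.** The main step shows that a divisor supported on the boundary of the principal stratum is not pseudoeffective on the locus of differentials with a double zero. Otherwise there is a section on that locus with a pole of some order $\beta>0$ along the nodal curves. We estimate its total pole order where $m-1$ further pairs of zeros collide simultaneously. Teichmüller curves give the upper bound $30\beta$, independently of $m$, because Siegel–Veech constants stay bounded in large genus. Moving the node gives a lower bound of order $\beta\log m$. These are incompatible for large $m$.

Teichmüller curves were used to study collisions of zeros in [Gh, C24]. The link between Stein complements and pseudoeffective normal bundles appears for smooth divisors in [HP].

**Conventions.** Moduli spaces are orbifolds, and divisor classes have rational coefficients. The words affine, Stein, ample and pseudoeffective refer to coarse spaces. Pseudoeffectivity is a closed condition, and it is preserved and reflected by pullback under generically finite surjective morphisms.

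## 2. A criterion for concavity

Call a connected complex manifold $Y$ *concave* if it has a continuous exhaustion function $\rho$ with the following property. For every $y$ outside some compact set, there is a holomorphic disc $\phi:\mathbb D\to Y$ with $\phi(0)=y$ and $\rho(\phi(\zeta))<\rho(y)$ for all $\zeta\ne0$.

**Lemma 2.1.** *Every plurisubharmonic function $\psi$ on a concave manifold is constant.*

*Proof.* Let $Q\neq\emptyset$ be a compact set as in the definition, and let $t>\max_Q\psi$. If the closed set $\{\psi\ge t\}$ is nonempty, then $\rho$ attains its minimum on it at some $y\notin Q$. On the disc through $y$ we have $\psi<t$ away from the centre. This contradicts the sub-mean inequality. So $\psi$ attains its maximum on $Q$ and is constant. ∎

**Proposition 2.2.** *Let $X$ be a normal projective variety of dimension at least two. Let $G$ be an effective $\mathbb Q$-Cartier divisor with smooth complement $Y$. If the restriction of $G$ to each component of its support is not pseudoeffective, then $Y$ is concave.*

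*Proof.* Take a log resolution $\pi$ that is an isomorphism over $Y$ and has an effective exceptional divisor $E$ with $-E$ relatively ample. For small $\epsilon>0$, the divisor $\pi^*G+\epsilon E$ again satisfies the hypothesis. On strict transforms this holds by openness. Each exceptional component is covered by contracted curves, on which the degree is negative.

So assume that $X$ is smooth and that $G=\sum c_jD_j$ has simple normal crossings, with all $c_j>0$. Put $u_j=-\log\|s_j\|^2$, where $s_j$ defines $D_j$ and the metric is smooth. Then $\theta_j=\sqrt{-1}\,\partial\bar\partial u_j$ extends smoothly to $X$ as the curvature of $\mathcal O(D_j)$.

By Yang's theorem [Ya], a line bundle on a projective manifold that is not pseudoeffective has a smooth metric whose curvature has a negative eigenvalue at every point. Fix a Hermitian metric on $X$. We obtain $\varphi_i\in C^\infty(X)$ and $c>0$ such that
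$$\Theta_i=\sum_j c_j\theta_j+\sqrt{-1}\,\partial\bar\partial\varphi_i$$
is less than $-2c$ on some unit vector of $T_pD_i$, for every $p\in D_i$.

Add large constants to the $u_j$ and choose $0<\epsilon<\min c_j$ small. We may then assume that $u_j\ge1$ and that each form $-\epsilon\theta_i+\sum_j\theta_j/u_j$ has norm less than $c$. Define
$$\rho_i=\sum_j(c_ju_j+\log u_j)-\epsilon u_i+\varphi_i,\qquad \rho=\min_i\rho_i .$$
Then $\rho$ is an exhaustion of $Y$. The Levi form of $\rho_i$ on a vector $v$ is at most
$$\Theta_i(v)+c|v|^2-|\partial u_i(v)|^2/u_i^2. \tag{2.1}$$

We claim that outside a compact set, this Levi form is negative definite on a complex $2$-plane wherever $\rho=\rho_i$. Suppose not, and take counterexamples $y_n\to p\in X\setminus Y$ with the same index $i$. The inequalities $\rho_i\le\rho_j$ give $u_i\ge u_j-O(1)$ at $y_n$, so $p\in D_i$.

Choose coordinates with $D_i=\{z_1=0\}$. Let $\xi$ be a constant vector field tangent to $D_i$, with $|\xi|=1$ and $\Theta_i(\xi)<-2c$ at $p$. Let $\xi'=z_1u_i\,\partial/\partial z_1$. Along the sequence,
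$$\xi'\to0,\qquad \partial u_i(\xi)/u_i\to0,\qquad \partial u_i(\xi')/u_i\to-1 .$$
So on $v=\alpha\xi+\alpha'\xi'$, the form (2.1) converges to a form that is at most $-c|\alpha|^2-|\alpha'|^2$. This proves the claim.

On such a plane through $y$, Taylor's formula reads
$$\rho_i=\rho(y)+\operatorname{Re}q(z)+\operatorname{Levi}(z)+o(|z|^2),$$
where $q$ is a holomorphic polynomial with $q(0)=0$. Parametrizing a curve germ in $\{q=0\}$ gives the required disc. ∎

## 3. Two families of test varieties

Fix once and for all an integer $m$ with
$$\sum_{j=1}^{m-1}\frac1j>270. \tag{3.1}$$
In Sections 3 and 4, the genus $g$ is sufficiently large in terms of $m$.

Let $\overline{\mathcal P}\to\overline{\mathcal M}_g$ be the bundle of lines in the Hodge bundle. It has dimension $4g-4$. Write $\eta=c_1(\mathcal O(-1))$ and $h=-\eta$, and let $\lambda$ be the Hodge class. Let $\Delta_i\subset\overline{\mathcal P}$ be the preimages of the boundary divisors, with classes $\delta_i$ and $\delta=\sum\delta_i$.

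Let $D$ be the closure of the locus of differentials with a multiple zero on a smooth curve. It is an irreducible divisor, and by Korotkin–Zograf [KoZ],
$$D=24\lambda+(6g-6)h-2\delta_0-3\sum_{i\ge1}\delta_i. \tag{3.2}$$
The principal stratum is the complement of $D\cup\bigcup_i\Delta_i$.

### 3.1. Teichmüller curves

Let $\mathcal U\subset\overline{\mathcal P}$ be the open set where the differential has nonzero residue at every node and only zeros of order at most two. It does not meet $\Delta_i$ for $i\geq1$.

Consider a point of $\mathcal U$ with $l$ nodes and $j$ double zeros $x_1,\dots,x_j$. Let $t_1,\dots,t_l$ be smoothing parameters of the nodes. Let $w_i=(z'-z'')^2$, where $z',z''$ are the two zeros near $x_i$ in a local coordinate.

The functions $t_1,\dots,t_l,w_1,\dots,w_j$ are part of a coordinate system. Indeed, the $t$'s are independent, and each $w_i$ can be varied separately while keeping the nodes. To do so, replace a disc $(\mathbb D,z^2dz)$ by $(\mathbb D,(z^2-w)dz)$, glued along the boundary by matching primitives. In these coordinates,
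$$\Delta_0=\{t_1\cdots t_l=0\},\qquad D=\{w_1\cdots w_j=0\}.$$

Let $\widetilde D$ be the smooth space of points of $\mathcal U$ with one marked double zero. Let $\mathcal U_j$ be the smooth space of points of $\mathcal U$ with exactly $j$ double zeros, labelled $x_1,\dots,x_j$. On $\mathcal U_j$, let $\mathcal N_i$ be the normal bundle of the branch $\{w_i=0\}$. Then
$$\mathcal O(D)|_{\mathcal U_j}=\mathcal N_1\otimes\dots\otimes\mathcal N_j .$$
Marking $x_1$ gives an immersion $\mathcal U_j\to\widetilde D$ with normal bundle $\mathcal N_2\oplus\dots\oplus\mathcal N_j$.

The transformation rule of $w_i$ under a change of coordinate gives $\mathcal N_i\cong T_{x_i}^{\otimes2}$. The leading coefficient of the differential at $x_i$ gives $\mathcal O(-1)\cong T_{x_i}^{\otimes(-3)}$. Using (3.2), we get on $\mathcal U_j$
$$c_1(\mathcal N_i)=-\tfrac23\eta,\qquad 12\lambda-\delta_0=\kappa_j\,\eta,\quad\text{where }\kappa_j=3g-3-\tfrac j3. \tag{3.3}$$

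**Lemma 3.1.** *For $1\le j\le m$, every component of $\mathcal U_j$ contains a Zariski dense union of complete curves $T$ with*
$$\eta\cdot T>0,\qquad 0\le\delta_0\cdot T\le20\,\eta\cdot T .$$

*Proof.* Labelling the double zeros is a finite étale cover, so we may ignore the labels. The stratum $\mathcal P(2^j,1^{2g-2-2j})$ is connected [KZ].

Let $T$ be the closure of a Teichmüller curve in this stratum. At its cusps, the differential keeps its zero orders and has nonzero residues at all nodes. Moreover $\eta\cdot T>0$, and $L(T)=\lambda\cdot T/\eta\cdot T$ is the sum of its nonnegative Lyapunov exponents (see [CM]). By (3.3),
$$0\le\frac{\delta_0\cdot T}{\eta\cdot T}=12L(T)-\kappa_j .$$

Let $Z$ be a proper Zariski closed subset of the stratum. Teichmüller curves are dense, and there are only countably many proper affine invariant submanifolds [EMM]. So we can choose Teichmüller curves $T_n$ contained neither in $Z$ nor in any of the first $n$ of these submanifolds. By [EMM, Theorem 2.3], their invariant probability measures converge to the Masur–Veech measure.

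The sum of exponents is the integral of a bounded continuous function [Fo]. Hence $L(T_n)$ converges to the sum $L$ for the whole stratum. By [EKZ, Theorem 1],
$$12L-\kappa_j=4\pi^2c_{\rm area},$$
where $c_{\rm area}$ is the area Siegel–Veech constant of the stratum. Finally, $c_{\rm area}\to\frac12$ uniformly over connected strata as $g\to\infty$ [Ag, CMSZ], and $2\pi^2<20$. ∎

### 3.2. Moving the node

Let $C$ be a smooth curve of genus $g-1$ and gonality greater than $2m+2$. A general curve has this property. Let
$$(p,q):B\to (C\times C)\setminus\text{diagonal}$$
be a nonconstant map from a smooth complete curve. Such curves pass through every point off the diagonal. Indeed, the difference map $C\times C\to\operatorname{Jac}C$ has the diagonal as its fibre over $0$, and we can pull back a hyperplane section avoiding $0$. Put $e=\deg p+\deg q$.

An effective divisor $F$ on $C$ of degree at most $2m+2$ has $h^0(F)=1$. By Serre duality,
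$$h^1(K_C+p+q-F)=\begin{cases}1&\text{if }F\ge p+q,\\0&\text{otherwise.}\end{cases} \tag{3.4}$$

For $0\le j\le m$, let $V_j\subset C^j$ be the dense open set of tuples of distinct points such that $\{p(b),q(b)\}\not\subset\{x_1,\dots,x_j\}$ for all $b\in B$. Set
$$\mathcal L_j=K_C+p+q-2(x_1+\dots+x_j).$$
By (3.4), the spaces $\mathbb PH^0(C,\mathcal L_j)$ form a projective bundle $Z_j\to B\times V_j$. There are forgetful maps $Z_{j+1}\to Z_j$. Gluing $p$ to $q$ gives a map $Z_0\to\Delta_0$.

If no $x_i$ equals $p$ or $q$, then $\mathcal L_j$ is base point free by (3.4). So a general point of $Z_j$ maps to a point of $\mathcal U$ with exactly $j$ double zeros.

For $j<m$, let $R_j\subset Z_j$ be the locus where the section of $\mathcal L_j$ has a multiple zero.

**Lemma 3.2.** *The locus $R_j$ is an irreducible divisor dominated by $Z_{j+1}$. Let $S\to B$ be a fibre of $Z_j\to V_j$, and let $f$ be $e$ times the class of a fibre of $S\to B$.*

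*(a) Numerically on $S$, we have $\lambda=0$, $\delta_i=0$ for $i\ge1$, and*
$$\delta_0=-(2g-4)f,\qquad D=(6g-6)h+(4g-8)f,$$
$$R_i=D-(4i+2)h-4if\qquad(i\le j).$$

*(b) Define $\ell_j(nh+n'f)=2jn+n'$. Then $\ell_j\ge0$ on every line bundle on $S$ that has a nonzero section.*

*Proof.* Let $I\subset Z_j\times C$ be the zero scheme of the first jet along $C$ of the universal section of $\mathcal L_j\otimes\mathcal O(1)$. Every component of $I$ has codimension at most two.

By (3.4), $I$ is a projective subbundle of codimension two over the points $(b,x,y)\in B\times V_j\times C$ with $\{p,q\}\not\subset\{x_1,\dots,x_j,y\}$. The remaining points form a set of codimension at least two, over which the fibres of $I$ are hyperplanes. They therefore contribute no component.

Thus $I$ is irreducible and generically reduced, with $Z_{j+1}$ as a dense open subset. It maps birationally onto $R_j$, since its general point has exactly $j+1$ double zeros. Writing $\pi$ for the projection along $C$, we get
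$$[R_j]=\pi_*\big((\mathcal L_j+h)(\mathcal L_j+K_C+h)\big).$$

For fixed $x$, the bundle $\mathcal L_i$ on $B\times C$ has degree $2g-2-2i$ on $C$. The graphs of $p$ and $q$ are disjoint, and adjunction gives
$$\mathcal L_i^2=(2g-4-4i)e,\qquad \mathcal L_i\cdot K_C=(2g-4)e .$$
Hence $R_i=(6g-8-4i)h+(4g-8-4i)f$.

The Hodge bundle $E_0$ over $B$ is an extension of $\mathcal O_B$ by a trivial bundle, via the residue. So $\lambda=0$. The normal bundle of $\Delta_0$ is $T_pC\otimes T_qC$, which gives $\delta_0$. Now (3.2) gives $D$, proving (a).

For (b), write $S=\mathbb P(E)$ with $E\subset E_0$. The quotient $E_0/E$ is filtered by $2j$ line bundles of degree $e$, so $\deg E=-2je$. The bundle $E$ contains the trivial subbundle with fibre $H^0(K_C-2\sum x_i)$, of corank one. Therefore $\operatorname{Sym}^nE^\vee$ is filtered by line bundles of degree at most $2jen$. This proves (b). ∎

## 4. Proof of Theorem A

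Put $G=D+4\sum_{i\ge0}\Delta_i$.

**Proposition 4.1.** *For large $g$, the restriction of $G$ to each component of its support is not pseudoeffective.*

*Proof.* The class $12\lambda-\delta$ is ample on $\overline{\mathcal M}_g$ [CH]. So $h+M(12\lambda-\delta)$ is ample on $\overline{\mathcal P}$ for large $M$. By (3.3) and Lemma 3.2(a), a small positive multiple $A$ of this class satisfies
$$A\cdot T\le\tfrac13\,\eta\cdot T,\qquad \ell_j(A)\le1\quad(0\le j<m), \tag{4.1}$$
for all curves $T$ of Lemma 3.1 and all choices of $C$ and $B$. If $G$ is pseudoeffective on a component, then some multiple of $G+A$ has a nonzero section on that component.

**The divisors $\Delta_i$ with $1\le i\le g/2$.** Fix the two components of the curve and the differential, and move the attaching point on the component of genus $g-i$. On the resulting curve, $\lambda=h=0$ and $G$ has degree $2-2(g-i)<0$. These curves cover a dense subset of $\Delta_i$.

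**The divisor $\Delta_0$.** The varieties $Z_0$ cover a dense subset of $\Delta_0$, and $\ell_0(G+A)\le-(4g-8)+1<0$. Apply Lemma 3.2(b).

**The divisor $D$.** Suppose that $s$ is a nonzero section of $k(G+A)$ on $D$, with $k>0$.

*Step 1: the order along the nodal locus.* Consider the universal curve over the open set of nonhyperelliptic curves that are smooth or irreducible with one node. Their dualizing sheaves are very ample. Blow up the locus of nodes.

Near a node the family is $uv=t$. On the blowup, $u\partial_u-v\partial_v$ extends to a field of lines tangent to the fibres of the original family. So each point of the blowup determines a length-two subscheme of its fibre. The differentials vanishing on this subscheme form a projective bundle $\mathcal X$ over the blowup. The space $\mathcal X$ is smooth and irreducible, and it dominates $D$.

Since $t=uv$, on $\mathcal X$ we have
$$\delta_0=\Gamma+2\Gamma',$$
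where $\Gamma'$ lies over the exceptional divisor and $\Gamma$ is the strict transform. The divisor $\Gamma$ is irreducible. It parametrizes a nodal curve $C/(p\sim q)$, a point $x\in C$, and a section of $K_C+p+q-2x$ up to scale. It meets $\Gamma'$ transversally along $\{x=p\}\cup\{x=q\}$. Put
$$a=\operatorname{ord}_\Gamma(s),\qquad\beta=4k-a .$$

On $\widetilde D$, the nodal divisor is reduced and has pure dimension $4g-6$. Differentials on hyperelliptic one-nodal curves depend on only $3g-3$ parameters. So the nodal divisor of $\widetilde D$ agrees generically with $\Gamma$. Dividing $s$ by the $a$-th power of its equation gives a nonzero regular section
$$\tilde s\in H^0\big(\widetilde D,\ kD+\beta\delta_0+kA\big).$$

*Step 2: Teichmüller curves force high multiplicity.* Let $\nu$ be the order of vanishing of $\tilde s$ along a component of $\mathcal U_j$. Its leading form has a nonzero summand, which is a section on that component of
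$$\mathcal N_1^{k}\otimes\bigotimes_{i=2}^j\mathcal N_i^{k-\alpha_i}\otimes\mathcal O(\beta\delta_0+kA),\qquad \sum\alpha_i=\nu .$$
Restrict it to a curve $T$ from Lemma 3.1 on which it is not identically zero. By (3.3) and (4.1),
$$\tfrac23(jk-\nu)\le\beta\,\frac{\delta_0\cdot T}{\eta\cdot T}+\frac k3 .$$
For $j=1$ we have $\nu=0$. Therefore
$$\beta>0,\qquad k\le60\beta,\qquad a\le4k. \tag{4.2}$$
For $j=m$ we obtain, along every component of $\mathcal U_m$,
$$(m-1)k-\nu\le30\beta. \tag{4.3}$$

*Step 3: moving the node bounds the multiplicity.* On $\mathcal X$, divide $s$ by the $a$-th power of the equation of $\Gamma$. The quotient is nonzero at a general point of $\Gamma$. Choose $C$ and $B$ so that the natural map $Z_1\to\Gamma$ passes through such a point. The quotient pulls back to a nonzero section $s_1$ on $Z_1$ of
$$kD+\beta\delta_0+2a\Gamma'+kA .$$
On the fibres $S$ of Lemma 3.2, the class of $\Gamma'$ is $f$.

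For $j=1,\dots,m-1$, proceed inductively. Let $n_j$ be the order of $s_j$ along $R_j$. Let $s_j'$ be the quotient of $s_j$ by the $n_j$-th power of the equation of $R_j$. Let $s_{j+1}$ be the pullback of $s_j'$ to $Z_{j+1}$. It is nonzero because $Z_{j+1}$ dominates $R_j$. Put $\nu_j=n_1+\dots+n_j$.

Restrict $s_j'$ to a general fibre $S$ of $Z_j\to V_j$. By Lemma 3.2(a),
$$d_j:=\ell_j(D)=(12j+4)g-12j-8,\qquad \ell_j(R_i)\ge d_j-16m^2\quad(i\le j).$$
Lemma 3.2(b), together with (4.1) and $2a\le8k$, gives
$$0\le kd_j-(2g-4)\beta+9k-\nu_j(d_j-16m^2).$$
Rearranging and using $k\le60\beta$, we get
$$k-\nu_j\ \ge\ \frac{2g-4-60(16m^2+9)}{d_j-16m^2}\,\beta .$$
As $g\to\infty$, the fraction tends to $1/(6j+2)$, which exceeds $1/(9j)$. So for $g$ large in terms of $m$ alone,
$$k-\nu_j\ge\frac{\beta}{9j}\qquad(1\le j\le m-1). \tag{4.4}$$

*Step 4: comparison.* Take a general point $z\in Z_m$. It maps to $\mathcal U_m$, and $s_m(z)\neq0$.

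The functions $w_1,\dots,w_m$ pull back to part of a coordinate system on $Z_0$ near the image of $z$. Indeed, on a variation $\dot\omega$ of the differential, $dw_i$ is a nonzero multiple of $\dot\omega(x_i)$, and these evaluations are independent by (3.4). Locally,
$$Z_j=\{w_1=\dots=w_j=0\},\qquad R_j=\{w_{j+1}\cdots w_m=0\}\subset Z_j .$$

By the construction in Step 3, the expansion of $s_1$ in $w_2,\dots,w_m$ contains the monomial
$$w_2^{\nu_1}w_3^{\nu_2}\cdots w_m^{\nu_{m-1}}$$
with coefficient $s_m$, up to a unit. Near this point $s_1$ is the pullback of $\tilde s$, again up to a unit. So the order $\nu$ of $\tilde s$ along the component of $\mathcal U_m$ through the image of $z$ is at most $\nu_1+\dots+\nu_{m-1}$. By (4.4) and (3.1),
$$(m-1)k-\nu\ \ge\ \sum_{j=1}^{m-1}(k-\nu_j)\ \ge\ \frac\beta9\sum_{j=1}^{m-1}\frac1j\ >\ 30\beta .$$
This contradicts (4.3). ∎

Choose $g_0\geq4$ so that Proposition 4.1 holds for all $g\ge g_0$.

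**Theorem 4.2.** *For $g\ge g_0$, every connected manifold $Y$ that is a finite étale cover of $\mathcal P(1^{2g-2})$ is concave.*

*Proof.* Let $X$ be the normalization of the coarse space of $\overline{\mathcal P}$ in the function field of $Y$. The pullback of $G$ has support $X\setminus Y$. Each of its components is finite over a component of $G$ and dominates it. Apply Propositions 4.1 and 2.2. ∎

Level structures provide such covers, so Theorem A follows from Lemma 2.1.

## 5. From concavity to cohomology

Let $Y$ be a concave manifold. Let $N\to Y$ be a holomorphic line bundle with a smooth metric of strictly negative curvature. For a continuous function $\varepsilon:Y\to\mathbb R_{>0}$, put
$$\widehat W=\{v\in N_y:\ |v|<\varepsilon(y)\},\qquad W=\widehat W\setminus(\text{zero section}).$$

**Proposition 5.1.**

*(a) Every holomorphic function on $W^r$ extends to $\widehat W^r$.*

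*(b) Let $\sigma:\widehat W^r\to\mathbb C^d$ be holomorphic, with $\sigma^{-1}(0)=\widehat W^r\setminus W^r$. Let $\mathbf e\in H^1(W^r,\mathcal K)$ be the class of the extension*
$$0\to\mathcal K\to\mathcal O^d\xrightarrow{\ \sigma\ }\mathcal O\to0 .$$
*Then its cup power $\mathbf e^{\otimes r}\in H^r(W^r,\mathcal K^{\otimes r})$ is nonzero.*

*Proof.* Let $Q=\{\rho\le c\}$, with $c$ so large that $\{\rho<c\}$ is nonempty and contains the compact set in the definition of concavity. Choose open sets $Q\subset\Omega'\Subset\Omega\Subset Y$.

*Step 1: an estimate.* We claim that there is $C\geq1$ such that
$$\sup_Q|a|\le C^k\sup_{\Omega'}|\bar\partial a| \tag{5.1}$$
for all $k\ge1$ and all smooth sections $a$ of $N^k$ over $\Omega'$. The same estimate holds with coefficients in a Hilbert space.

Every $y\in Q$ is the centre of a small nonconstant disc $\phi:\overline{\mathbb D}\to\Omega'$ with boundary in $\{\rho<c\}$. Solving a Dirichlet problem gives a holomorphic frame $v$ of $\phi^*N$ with $|v|=1$ on the boundary. Since the curvature is negative, $|v(0)|<1$.

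Translating $\phi$ in a chart gives such discs for nearby centres. By compactness, we may assume uniformly in $y$ that $|v(0)|\le\vartheta<1$, and that $|v|^{-1}$ and $|\phi'|$ are bounded. The Cauchy–Pompeiu formula for $\phi^*a/v^k$ then gives
$$|a(y)|\le\vartheta\sup_Q|a|+C_1^k\sup_{\Omega'}|\bar\partial a| .$$
Taking the supremum over $y\in Q$ proves (5.1).

In particular, $H^0(Y,N^k)=0$ for $k\ge1$. Expand a holomorphic function on $W^r$ in a Laurent series in one fibre variable. With the other factors fixed, the coefficient of degree $-k$ is a section of $N^k$, so it vanishes. This proves (a).

*Step 2: a functional on one factor.* Rescale the metric so that the unit disc bundle $\widehat W_1$ over $\Omega$ is relatively compact in $\widehat W$. Let $W_1=\widehat W_1\cap W$.

Let $\mathsf H$ be the Hilbert space of $L^2$ holomorphic functions on $\widehat W_1$ that vanish on the zero section, for a smooth circle-invariant volume form on $N$. It is the orthogonal sum of the subspaces $\mathsf H_k$ of fibre degree $k\ge1$. Write $\operatorname{pr}_k$ for the projections and $\operatorname{ev}_x$ for evaluation at $x$.

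Fixing all but one variable in $\sigma$ shows that $\operatorname{ev}_x\neq0$ for $x\in W_1$. So there are smooth maps $a:W_1\to\mathsf H$ with $\operatorname{ev}_x(a(x))=1$ for all $x$. Call such maps *normalized*.

Let $\Sigma$ be the circle bundle of radius $\tau=1/(4C)$ over $\overline{\Omega'}$. We show that $\sup_\Sigma\|\bar\partial a\|$ has a positive lower bound over all normalized $a$. For $x\in\Sigma$, put
$$a_k(x)=\int_{S^1}\zeta^k\operatorname{pr}_k a(\zeta x)\,d\zeta,$$
where $d\zeta$ is Haar probability measure.

The expression $a_k(x)\otimes(x/\tau)^k$ is circle invariant, so it defines a section of $\mathsf H_k\otimes N^k$. Its $\bar\partial$ is computed by differentiating along horizontal $(0,1)$-vectors for the Chern connection, and these are tangent to $\Sigma$. By (5.1), for $x\in\Sigma$ over $Q$,
$$\|a_k(x)\|\le C_2C^k\sup_\Sigma\|\bar\partial a\| .$$

Fix such an $x$. Comparing with the point of norm $1/2$ on the same ray shows that $\operatorname{ev}_x$ has norm at most $C_3(2\tau)^k$ on $\mathsf H_k$. Averaging the normalization over the circle gives
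$$1=\sum_{k\ge1}\operatorname{ev}_x(a_k(x))\le C_2C_3\sum_{k\ge1}2^{-k}\,\sup_\Sigma\|\bar\partial a\| .$$
This is the desired lower bound.

Fix a normalized map $a^0$. By Hahn–Banach, there is a linear functional $\Lambda$ on smooth $\mathsf H$-valued $(0,1)$-forms on $W_1$, bounded for the supremum norm on $\Sigma$, such that
$$\Lambda(\bar\partial a^0)=1,\qquad\Lambda(\bar\partial b)=0\ \text{ whenever }\operatorname{ev}_x(b(x))\equiv0. \tag{5.2}$$

*Step 3: products.* The functional $\Lambda$ is bounded for a Sobolev Hilbert norm near $\Sigma$. So $\Lambda^{\otimes r}$ is defined on smooth $(0,r)$-forms on $W_1^r$ with values in the Hilbert tensor power $\mathsf H^{\otimes r}$. It acts on the part of degree one in each factor, and it can be evaluated one factor at a time in any order.

Let $\mathcal K_j=\ker\operatorname{ev}_{x_j}$, a holomorphic subbundle of the trivial bundle $\mathsf H$ over $W_1^r$. If $\xi$ is a smooth $(0,r-1)$-form with values in $\mathcal K_1\otimes\dots\otimes\mathcal K_r$, then
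$$\Lambda^{\otimes r}(\bar\partial\xi)=0. \tag{5.3}$$
Indeed, for the term differentiated in $x_j$, apply $\Lambda$ in the other variables first and then use (5.2).

Define $M_j(x):\mathbb C^d\to\mathsf H$ by
$$M_j(x)u=\sum_iu_i\,\sigma_i(x_1,\dots,x_{j-1},\,\cdot\,,x_{j+1},\dots,x_r).$$
This depends holomorphically on $x$, and $\operatorname{ev}_{x_j}\circ M_j(x)=\sigma(x)$. So $M_j$ maps $\mathcal K$ into $\mathcal K_j$.

Up to sign, $\mathbf e$ is represented by $\bar\partial u$ with $u=\bar\sigma/|\sigma|^2$. The difference $M_ju-a^0(x_j)$ is a section of $\mathcal K_j$. Hence the forms $\bigotimes_jM_j\bar\partial u$ and $\bigotimes_j\bar\partial a^0(x_j)$ differ by some $\bar\partial\xi$ as in (5.3), and
$$\Lambda^{\otimes r}\Big(\bigotimes_jM_j\bar\partial u\Big)=1 .$$
If $\mathbf e^{\otimes r}$ were zero, then (5.3) would make the left side zero. ∎

## 6. Proof of Theorem B

Let $P$ be a nonhyperelliptic component of $\mathcal P(\mu)$, and let $H\subset\mathcal H(\mu)$ be its preimage.

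The class $\eta$ is ample on every projectivized stratum. Indeed, if there are $n$ zeros and poles, then $(2g-2+n)\eta=\kappa+\sum\psi_i$, which is the restriction of an ample class on $\overline{\mathcal M}_{g,n}$ (see [C24, §4]).

### 6.1. The concave manifold

Consider points $(X,[\omega])$ of the principal stratum in genus $g_0$, with a level-$3$ structure and labelled zeros $z_1,\dots,z_{2g_0-2}$. Add isomorphisms $T_{z_1}X\cong T_{z_i}X$ preserving the quadratic forms given by the leading coefficients of $\omega$. These data form a finite étale cover of the stratum. Let $Y$ be a component. It is concave by Theorem 4.2.

Let $N=T_{z_1}X$. Since $N^{-2}\cong\mathcal O(-1)$ is ample on $Y$, the bundle $N$ has a metric of strictly negative curvature.

A nonzero $v\in N$ determines a multiple $\omega_v$ of $\omega$ and coordinates $\zeta_i$ at $z_i$, by the conditions
$$\omega_v=\zeta_i\,d\zeta_i,\qquad d\zeta_i(v)=1 .$$
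These coordinates are defined on disjoint discs of radius at least $c(y)/|v|$, for some continuous $c:Y\to\mathbb R_{>0}$.

### 6.2. Gluing

We use the residue-free case of the plumbing construction of [BCGGM]. Put $g'=g-3r(g_0-1)\ge2$.

Gendron and Tahar [GT, Theorem 1.1] proved that in positive genus, a meromorphic stratum realizes every tuple of residues that has sum zero and is nonzero at the simple poles. So there is a differential $(X_0,\omega_0)$ of genus $g'$ with the singularities $\mu$ and with $r(2g_0-2)$ additional triple poles of residue zero. For some $R>0$, the additional poles have disjoint neighbourhoods $\{|\zeta|>R\}$ on which $\omega_0=\zeta\,d\zeta$.

Take small nonzero vectors $v_1,\dots,v_r\in N$, with surfaces $(X_j,\omega_{v_j})$. Match their zeros with the additional poles by a fixed bijection. For each matched pair, remove $\{|\zeta|\le R\}$ from $X_j$ and $\{|\zeta|\ge2R\}$ from $X_0$. Then identify the annuli $\{R<|\zeta|<2R\}$.

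The differentials agree on the annuli, and the result has genus $g$ and type $\mu$. For $W$ as in Section 5, with $\varepsilon$ small enough, this gives a holomorphic map
$$\Phi:W^r\to\mathcal H(\mu).$$
When some $v_j$ tends to the zero section, the glued curve contains a nonseparating annulus whose modulus tends to infinity. So the curve leaves every compact subset of $\mathcal M_g$.

We can arrange that $\Phi$ takes values in $H$. Its image is connected. It does not lie in a hyperelliptic component, because the glued curves degenerate to a stable curve having a general curve of genus $g_0$ as a component. By Kontsevich–Zorich [KZ] and Boissy [Bo], there is either one nonhyperelliptic component or two. In the second case they are distinguished by the spin parity
$$\sum_i(\operatorname{ind}\alpha_i+1)(\operatorname{ind}\beta_i+1)\pmod 2 .$$
Here $(\alpha_i,\beta_i)$ is a symplectic basis of simple closed curves, and $\operatorname{ind}$ is the turning number in the flat structure.

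Take $\alpha_1$ to be the core of one gluing annulus. It has index $\pm2$, and we may assume that $\beta_1$ is the only basis curve crossing this annulus. Now replace $\zeta$ by $-\zeta$ at the corresponding pole of $X_0$. This inserts a half twist in $\beta_1$, which changes the total variation of $\arg(\zeta\,d\zeta)$ by $\pm2\pi$. So $\operatorname{ind}\beta_1$ changes by one, and the parity changes. Both components are therefore reached.

### 6.3. The cohomology class

Embed the coarse space of $P$ in a projective space $\mathbb P^n$ by sections of a power of $\mathcal O(-1)$. These sections define a map $\iota:H\to\mathbb C^{n+1}\setminus\{0\}$. Choose homogeneous polynomials $F_1,\dots,F_d$ of the same positive degree whose common zero set on the closure $\overline P$ is $\overline P\setminus P$. They define a morphism $F:P\to\mathbb P^{d-1}$.

By Proposition 5.1(a), $\iota\circ\Phi$ extends holomorphically to $\widehat W^r$, with values in the affine cone over $\overline P$. At a point of $\widehat W^r\setminus W^r$, its value cannot be a nonzero vector lying over $P$, because the curves degenerate there. Hence
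$$\sigma=(F_1,\dots,F_d)\circ\iota\circ\Phi$$
vanishes exactly on $\widehat W^r\setminus W^r$.

Let $\mathbf e_P\in H^1(P,F^*\Omega^1_{\mathbb P^{d-1}})$ be the pullback of the class of the Euler sequence
$$0\to\Omega^1_{\mathbb P^{d-1}}\to\mathcal O_{\mathbb P^{d-1}}(-1)^{d}\to\mathcal O_{\mathbb P^{d-1}}\to0 .$$
Its pullback along $W^r\to H\to P$ is the class $\mathbf e$ of Proposition 5.1(b). So the algebraic class
$$\mathbf e_P^{\otimes r}\in H^r\big(P,(F^*\Omega^1_{\mathbb P^{d-1}})^{\otimes r}\big)$$
has nonzero pullback to $W^r$. It is therefore nonzero on $P$ and on $H$, both algebraically and analytically. This proves Theorem B. ∎

## References

[Ag] A. Aggarwal, *Large genus asymptotics for Siegel–Veech constants*, Geom. Funct. Anal. 29 (2019).

[BCGGM] M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky, M. Möller, *Compactification of strata of Abelian differentials*, Duke Math. J. 167 (2018).

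[Bo] C. Boissy, *Connected components of the strata of the moduli space of meromorphic differentials*, Comment. Math. Helv. 90 (2015).

[C19] D. Chen, *Affine geometry of strata of differentials*, J. Inst. Math. Jussieu 18 (2019).

[C24] D. Chen, *Nonvarying, affine, and extremal geometry of strata of differentials*, arXiv:2209.05539.

[CH] M. Cornalba, J. Harris, *Divisor classes associated to families of stable varieties, with applications to the moduli space of curves*, Ann. Sci. École Norm. Sup. 21 (1988).

[CM] D. Chen, M. Möller, *Nonvarying sums of Lyapunov exponents of Abelian differentials in low genus*, Geom. Topol. 16 (2012).

[CMSZ] D. Chen, M. Möller, A. Sauvaget, D. Zagier, *Masur–Veech volumes and intersection theory on moduli spaces of Abelian differentials*, Invent. Math. 222 (2020).

[CT] D. Chen, G. Tahar, *Complete subvarieties in the projectivized strata of meromorphic differentials*, arXiv:2511.07102.

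[CY] D. Chen, F. Yu, *An algebro-geometric perspective on the topology of moduli spaces of differentials*, arXiv:2601.13127.

[EKZ] A. Eskin, M. Kontsevich, A. Zorich, *Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichmüller geodesic flow*, Publ. Math. IHÉS 120 (2014).

[EMM] A. Eskin, M. Mirzakhani, A. Mohammadi, *Isolation, equidistribution, and orbit closures for the SL(2,ℝ) action on moduli space*, Ann. of Math. 182 (2015).

[Fo] G. Forni, *Deviation of ergodic averages for area-preserving flows on surfaces of higher genus*, Ann. of Math. 155 (2002).

[Ge] Q. Gendron, *Les strates ne possèdent pas de variétés complètes*, C. R. Math. 358 (2020).

[Gh] I. Gheorghita, *Effective divisors in the projectivized Hodge bundle*, arXiv preprint (2018).

[GT] Q. Gendron, G. Tahar, *Différentielles abéliennes à singularités prescrites*, J. Éc. polytech. Math. 8 (2021).

[HP] A. Höring, T. Peternell, *Stein complements in compact Kähler manifolds*, arXiv:2111.03303.

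[KoZ] D. Korotkin, P. Zograf, *Tau function and moduli of differentials*, Math. Res. Lett. 18 (2011).

[KZ] M. Kontsevich, A. Zorich, *Connected components of the moduli spaces of Abelian differentials with prescribed singularities*, Invent. Math. 153 (2003).

[LM] E. Looijenga, G. Mondello, *The fine structure of the moduli space of abelian differentials in genus 3*, Geom. Dedicata 169 (2014).

[Mo] G. Mondello, *On the cohomological dimension of the moduli space of Riemann surfaces*, Duke Math. J. 166 (2017); arXiv:1405.2608.

[Mu] S. Mullane, *Semipositivity and complete subvarieties of projectivised strata of holomorphic differentials*, arXiv:2610.41287.

[Ya] X. Yang, *A partial converse to the Andreotti–Grauert theorem*, Compos. Math. 155 (2019).
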